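\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\m}{\mathfrak m}
\newcommand{\K}{\mathcal K}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Pl}{Pl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\title[Eigenfunctions tiled by monochromatic waves]{Eigenfunctions tiled by monochromatic waves and the sharp constant in Pleijel's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq3$ we construct a smooth metric on $S^n$, arbitrarily close to the round one, whose Laplace eigenfunctions reproduce any given monochromatic wave, at the scale of the wavelength, over almost all of the sphere. It follows that in these dimensions the best constant in Pleijel's nodal domain theorem is the optimal spectral partition constant. This is larger than the constant for boxes, and within a factor $O(n)$ of Pleijel's own bound. On the same manifold every distribution of topologies of the zero set components occurs as a limit, and the quasi-symmetry conjecture fails.
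\end{abstract}

\maketitle

\section{Introduction}

Let $E_1(\R^n)$ be the space of monochromatic waves, that is, of real solutions on $\R^n$ to
\[\Delta f+f=0.\]
On a closed Riemannian manifold $(\mathcal M,g)$, a solution of $\Delta_gu+\lambda^2u=0$ looks like such a wave at the scale $1/\lambda$. We ask whether anything more can be said about its appearance at a \emph{typical} point.

Put $Q_R=[0,R]^n$ and let $f\in E_1(\R^n)$. We say that $u$ is \emph{$\ep$-tiled by $f|_{Q_R}$} if $0$ is a regular value of $u$, and there are embeddings $\Theta_i:Q_R\to\mathcal M$ with disjoint images, and constants $a_i>0$, such that
\[
\vol\Big(\mathcal M\setminus\bigcup_i\Theta_i(Q_R)\Big)<\ep,\qquad
\|\lambda^2\Theta_i^*g-dx^2\|_{C^0}<\ep,\qquad
\|a_i\,u\circ\Theta_i-f\|_{C^1}<\ep .
\]
Our main result is that one smooth metric admits all such tilings.

\begin{theorem}\label{T:tiling}
Let $n\geq3$. Every $C^\infty$ neighborhood of the round metric on $S^n$ contains a metric $g_*$ with the following property. For all $f\in E_1(\R^n)$, $R>0$ and $\ep>0$, infinitely many simple eigenvalues of $g_*$ have an eigenfunction that is $\ep$-tiled by $f|_{Q_R}$.
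\end{theorem}

The first application is to the number $\mathcal N(u)$ of nodal domains. For an orthonormal eigenbasis $\{u_k\}$, ordered by eigenvalue, set
\[\Pl(\mathcal M,g)=\limsup_{k\to\infty}\frac{\mathcal N(u_k)}{k}.\]
Let $\omega_n$ be the volume of the unit ball and $j$ the first positive zero of $J_{n/2-1}$. Pleijel's theorem \cite{Pl}, in the form proved by B\'erard and Meyer \cite{BM}, is the bound $\Pl\leq\gamma_n$, while irrational rectangular boxes have $\Pl=\rho_n$. Here
\[\gamma_n=\frac{(2\pi)^n}{\omega_n^2\,j^n},\qquad \rho_n=\frac{2^n}{\omega_n\,n^{n/2}},\qquad \frac{\gamma_n}{\rho_n}=\Big(\frac{2\pi}{e}\Big)^{n/2+o(n)}.\]
Bourgain \cite{Bou} and Steinerberger \cite{St} showed that $\gamma_2$ is not optimal, and Donnelly \cite{Do} treated higher dimensions. Polterovich \cite{Po} conjectured that the optimal constant for regular planar domains is $\rho_2=2/\pi$, and $\rho_n$ is the corresponding candidate in dimension $n$ (see \cite{HP,Bob}).

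Let $N(R)$ be the largest number of disjoint open subsets of $Q_R$ whose first Dirichlet eigenvalues are at most $1$. The spectral partition constant is
\[\mathfrak P_n=\frac{(2\pi)^n}{\omega_n}\,\delta_n,\qquad \delta_n=\sup_{R>0}\frac{N(R)}{R^n}.\]

\begin{theorem}\label{T:pleijel}
Let $n\geq3$.
\begin{enumerate}
\item[(i)] The maximum of $\Pl(\mathcal M,g)$ over closed smooth Riemannian $n$-manifolds is $\mathfrak P_n$. It is attained by $(S^n,g_*)$, for every choice of eigenbasis.
\item[(ii)] We have $\mathfrak P_n>\rho_n$, and $c\,\gamma_n/n\leq\mathfrak P_n\leq\gamma_n$ with an absolute constant $c>0$.
\end{enumerate}
\end{theorem}

That partitions bound Pleijel's constant from above is well known \cite{HH}. The new assertion is that nothing is lost in this bound, even though the nodal domains of an eigenfunction must alternate in sign and their ground states must fit together smoothly.

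The second application is to topology. Let $H(n-1)$ be the set of diffeomorphism types of closed connected hypersurfaces in $\R^n$. If $0$ is a regular value of $u:S^n\to\R$, let $\mathcal C(u)$ be the set of components of $u^{-1}(0)$, and $\mu_{\mathcal C(u)}$ the empirical distribution of their types. For monochromatic \emph{random} waves, Sarnak and Wigman \cite{SW} proved that this distribution has a universal limit. Canzani and Sarnak \cite{CS} proved that the limit charges every type, by realizing each type as one component of the zero set of a wave. For eigenfunctions we can prescribe almost all of the components at once.

\begin{theorem}\label{T:topology}
Let $n\geq3$ and let $\mu$ be any probability measure on $H(n-1)$. There is a sequence of eigenfunctions $u$ of $(S^n,g_*)$, with simple eigenvalues $\lambda^2\to\infty$, along which
\[\mu_{\mathcal C(u)}\to\mu,\qquad |\mathcal C(u)|\asymp\lambda^n,\qquad \vol\{u<0\}\to0.\]
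\end{theorem}

\begin{remark}
For real analytic metrics, Donnelly and Fefferman \cite{DF} proved that the ratio $\vol\{u>0\}/\vol\{u<0\}$ is bounded above and below over nonconstant eigenfunctions. The quasi-symmetry conjecture (see \cite{LM}) asserts this for smooth metrics. Theorem \ref{T:topology} disproves it in every dimension $n\geq3$.
\end{remark}

\begin{remark}
The closest earlier results are OpenAI's smooth counterexamples \cite{O1,O2} to Yau's upper bound for nodal volume, one of which is a nearly round metric on $S^3$. They show that a smooth metric allows the local frequency to exceed $\lambda$ by an unbounded factor on average. They prompted the construction below, and we claim no priority for that phenomenon. We use no result from them; Theorem \ref{T:tiling} recovers the failure of Yau's bound on taking $f=e^{Kx_1}\sin(\sqrt{1+K^2}\,x_2)$ with $K$ large. On a \emph{single} ball of radius $R/\lambda$, every wave is already approximated by round spherical harmonics \cite{EPT}.
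\end{remark}

\begin{remark}
The method needs $n\geq3$, and we prove nothing about Polterovich's conjecture in the plane. Nor does Theorem \ref{T:tiling} conflict with the random wave model for chaotic systems. The metric $g_*$ is built for the purpose, and the constants $a_i$ vary enormously from tile to tile.
\end{remark}

Here is the plan of the proof. We place the desired wave at the bottom of many small wells, where the eigenfunction is much smaller than on the surrounding walls. The walls hide the errors made in cutting the wave off. In Section \ref{S:packets} we give a pointwise condition on a function $\Phi$ under which approximate eigenfunctions of size $e^{\lambda\Phi}$ exist. In Section \ref{S:envelopes}, the core of the paper, we construct such a $\Phi$ whose wells have the width of a wavelength, are very deep, and fill almost all of the volume. In Section \ref{S:tiling} we perturb the metric to make the approximate eigenfunction exact, and prove Theorem \ref{T:tiling}. Theorems \ref{T:pleijel} and \ref{T:topology} are deduced in Sections \ref{S:count} and \ref{S:topology}.

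\section{Monochromatic wave packets}\label{S:packets}

We write $L=\log\lambda$. Constants may depend on the metric and on other fixed choices, but not on $\lambda$ or $L$, which are always large.

As in \cite{EP,CS}, waves in $\R^n$ come from the Lax--Malgrange Theorem \cite{La,Ma}: if $U\subset\R^n$ is open and $\R^n\setminus U$ has no compact component, then every solution of $\Delta f+f=0$ in $U$ is a limit of elements of $E_1(\R^n)$, in $C^1$ on compact subsets of $U$. Waves on the manifold will be assembled from packets lying under a prescribed envelope.

For a vector $p\neq0$ and a symmetric bilinear form $H$, put $\hat p=p/|p|$ and define the \emph{margin}
\[\m(p,H)=\max_{|e|=1,\ e\perp p}H(e,e)+\min\{0,H(\hat p,\hat p)\}.\]
Rotating $\hat p$ to $\hat p'$ shows that
\begin{equation}\label{E:lip}
|\m(p,H)-\m(p',H')|\leq C\|H-H'\|+C\|H\|\,\frac{|p-p'|}{|p|}.
\end{equation}
For a smooth function without critical points we write $\m(\varphi)=\m(\nabla\varphi,\nabla^2\varphi)$.

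\begin{definition}
A \emph{landscape} is a function that is locally the maximum of finitely many smooth functions with nonzero gradient and positive margin. A \emph{basin} of a landscape $\Phi$, at level $a$, is a relatively compact open set $D$ with $\Phi<a$ in $D$ and $\Phi=a$ on $\partial D$.
\end{definition}

We need a quantitative version for functions that depend on $\lambda$.

\begin{definition}\label{D:envelope}
A family of $\lambda$-Lipschitz functions $\Phi=\Phi_\lambda$ on $\mathcal M$ is an \emph{envelope on $X\subset\mathcal M$} if there is a constant $A$ with the following property. For each $x\in X$ there are $\ell\in(0,1]$, a vector $p$ of length $s\in[A^{-1},\lambda]$, and a form $H$, such that
\begin{gather*}
\Phi(\exp_xy)\geq\Phi(x)+p\cdot y+\tfrac12H(y,y)\qquad\text{for }|y|\leq\ell,\\
\|H\|\leq L^A\,\frac s\ell,\qquad \m(p,H)\geq L^{-A}\,\frac s\ell,\qquad \lambda s\ell\geq e^{\sqrt L}.
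\end{gather*}
\end{definition}

\begin{proposition}\label{P:packets}
Let $\Phi$ be an envelope on $X$, put $E=e^{\lambda\Phi}$, and fix $N$. For each $x\in X$ there are real smooth functions $w_0,\dots,w_n$, supported in $B(x,\lambda^{-1/3})$, such that
\[|\nabla^kw_i|\leq C\lambda^{3k}E,\qquad |\nabla^k(\Delta_g+\lambda^2)w_i|\leq\lambda^{-N}E\qquad(k\leq N).\]
Moreover, the least singular value of the matrix with rows $(w_i(x),\nabla w_i(x))$ is at least $\lambda^{-3}E(x)$.
\end{proposition}

\begin{proof}
Take normal coordinates $y$ at $x$ in which $p=se_1$ and the maximum in the margin is attained at $e_2$. Put $\mu=L^{-A}s/\ell$ and $\kappa=\sqrt{1+s^{-2}}$. Then $H_{11}+\kappa^2H_{22}\geq\kappa^2\mu$, so
\[\mu':=\frac{H_{11}+\kappa^2H_{22}}{1+\kappa^2}\geq\frac\mu2.\]
Write $y=(y',y'')$ with $y'=(y_1,y_2)$. The forms $\re\big(c(y_1+iy_2/\kappa)^2\big)$, $c\in\C$, are exactly the quadratic forms $q(y')$ with $q_{11}+\kappa^2q_{22}=0$. Choose $c$ so that this form is $H(y',y')-\mu'|y'|^2$, and set
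\[2q(y)=c(y_1+iy_2/\kappa)^2-\big(\|H\|+\mu+4\|H\|^2/\mu\big)|y''|^2.\]
Then $2\re q(y)\leq H(y,y)-\frac\mu4|y|^2$.

Rescale by $y=\varrho Y$, where $\lambda\mu\varrho^2=L^2$. Put $T=\lambda s\varrho$, $\zeta=e_1+i\kappa e_2$ and $S(Y)=\lambda q(\varrho Y)$. Definition \ref{D:envelope} gives
\[\varrho\leq\min\{\ell,\lambda^{-1/3}\},\qquad e^{\sqrt L/2}\leq T\leq\lambda^2,\qquad T\varrho^2\leq\lambda^{-1/4}.\]
The coefficients of $S$ are at most $L^C$, and for real $|Y|\leq1$,
\begin{equation}\label{E:gauss}
E(x)\,|e^{T\zeta\cdot Y+S(Y)}|\leq E(\exp_x\varrho Y)\,e^{-L^2|Y|^2/8}.
\end{equation}

In these coordinates $\Delta_g=(\delta^{ij}+O(|y|^2))\partial_i\partial_j+O(|y|)\partial$. Let $\Delta'$ be obtained by replacing the coefficients with their Taylor polynomials of a large fixed degree $N'$. Since $T^2\zeta\cdot\zeta=-\lambda^2\varrho^2$ and $\zeta\cdot\nabla S=0$,
\[\varrho^2e^{-T\zeta\cdot Y-S}(\Delta'+\lambda^2)e^{T\zeta\cdot Y+S}=2T(\zeta\cdot\nabla_Y+\mathcal D).\]
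Here $\mathcal D$ has order two, and its coefficients are polynomials bounded on the complex ball $|Y|\leq3$ by $L^C(T\varrho^2+T^{-1})\leq L^{-5}$.

On holomorphic functions, $\zeta\cdot\nabla$ has a right inverse $I$, given by integration from the Hermitian orthogonal complement of $\zeta$. Its sup norm is at most $3$ on each centered ball of radius at most $3$. Let $a_0$ be one of the $n+1$ functions
\begin{equation}\label{E:amplitudes}
1,\quad Y_1+iY_2/\kappa,\quad -i,\quad Y_3,\ \dots,\ Y_n,
\end{equation}
all of which are annihilated by $\zeta\cdot\nabla$. Set $K=\lceil L\rceil$, $a_{k+1}=-I\mathcal Da_k$ and $a=a_0+\dots+a_{K-1}$. Apply Cauchy's estimates, shrinking the radius by $1/K$ at each step. Each step gains a factor $CL^{-5}K^2\leq L^{-2}$. Hence on the complex ball $|Y|\leq2$,
\[a=a_0+O(L^{-2}),\qquad (\zeta\cdot\nabla+\mathcal D)a=\mathcal Da_{K-1}=O(L^{-2K}).\]

Let $\chi$ be supported in $|Y|<1$ and equal to $1$ for $|Y|\leq\frac12$, and put
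\[w=E(x)\,\chi(Y)\re\big(a\,e^{T\zeta\cdot Y+S}\big).\]
A derivative in $y$ costs at most a factor $C\lambda^3$. Up to fixed powers of $\lambda$, the errors in the equation relative to $E$ are $L^{-2K}$ from the amplitude, $e^{-L^2/32}$ from the cutoff, by \eqref{E:gauss}, and $\lambda^{-N'/3}$ from the Taylor expansion. This proves the estimates when $N'$ is large.

Finally, as $a_0$ runs through \eqref{E:amplitudes}, the vectors
\[E(x)^{-1}\big(w,\ \partial_{Y_1}w-Tw,\ (\kappa T)^{-1}\partial_{Y_2}w,\ \partial_{Y_3}w,\dots,\partial_{Y_n}w\big)\big|_{Y=0}\]
form the standard basis up to $O(L^{-2})$. Since $T\leq\lambda^2$, the last claim follows.
\end{proof}

Positivity of the margin is a form of H\"ormander's bracket condition, and the $w_i$ are pseudomodes of the kind constructed in \cite{Ho,DSZ}. We have included the construction because the local large parameter $\lambda s\ell$ may be smaller than every power of $\lambda$, while the errors must be smaller than any prescribed negative power.

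\section{Construction of the envelopes}\label{S:envelopes}

\subsection{Corrugation}
We steepen a landscape by repeated corrugation, in the spirit of \cite{Na}. The pattern is
\[h=\sin x_2\,\sin x_3,\qquad \psi=-\beta h^2,\qquad P(x)=x_1+\psi(x_2,x_3),\]
where $\beta>0$ is a small absolute constant. From $h\nabla^2h-dh\otimes dh=-\mathrm{diag}(\sin^2x_3,\sin^2x_2)$ we get
\begin{equation}\label{E:psi}
\nabla^2\psi(v,v)\geq2\beta h^2|v|^2\ \text{ if }v\in\R^2,\ v\perp\nabla h;\qquad |\nabla\psi|\leq C\beta|h|,\qquad |\nabla^2\psi|\leq C\beta.
\end{equation}
In particular $\m(P)\geq(2\beta-C\beta^3)h^2>0$ in the interior of $\K=[0,\pi]^n$.

In the next lemma $L$ is any large number and $M=L^{13}$. We work in a fixed coordinate chart in which $g$ is uniformly elliptic with bounded derivatives. Cubes are coordinate cubes; derivatives, distances and volumes are Riemannian. We say that $\varphi$ has \emph{scale $\ell$} on a set if it has no critical points there and
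\[|\nabla^k\varphi|\leq M\ell^{1-k}|\nabla\varphi|\qquad(k=2,3).\]
A point is \emph{$\ell$-good} if $\m(\varphi)\geq|\nabla\varphi|/(M\ell)$ there.

\begin{lemma}\label{L:corrugation}
There are constants $b>1$ and $c>0$ with the following property. Let $\ell\leq1$ and $L^{-2b}\leq\ell'/\ell\leq L^{-b}$. Let $Q$ be a cube of side $M^{-10}\ell$, and let $\varphi$ be smooth and of scale $\ell$ on the $\ell/2$-neighborhood of $Q$. Suppose that $Q$ contains an $\ell$-good point $x_0$, and put $s=|\nabla\varphi(x_0)|$. Then there is a smooth $\varphi'$ on $Q$, equal to $\varphi$ near $\partial Q$, such that:
\begin{enumerate}
\item[(i)] $\varphi'$ has scale $\ell'$, $\ \m(\varphi')\geq s/(4M\ell)$, and $1-L^{-2}\leq|\nabla\varphi'|/|\nabla\varphi|\leq2$.
\item[(ii)] $\int_Q|\nabla\varphi'|^{-1}\leq(1-c)\int_Q|\nabla\varphi|^{-1}$.
\item[(iii)] All but a fraction $L^{-2}$ of $Q$ consists of points that are $\ell'$-good for $\varphi'$ and at distance at least $\ell'$ from $\partial Q$.
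\item[(iv)] All but a fraction $L^{-2}$ of $Q$ is covered by \emph{cells} $\Theta(\K)\subset Q$ with disjoint interiors. The charts $\Theta$ are defined on $B(0,L)$ and satisfy
\[\ell'^{-2}\Theta^*g=dx^2+O(L^{-1})\ \text{ in }C^2(B(0,L)),\qquad \frac{\varphi'\circ\Theta}{s\ell'}=\mathrm{const}+P+O(L^{-1})\ \text{ in }C^2(\K).\]
\end{enumerate}
\end{lemma}

The lemma can be iterated because the conclusions involve the same $M$ as the hypotheses.

\begin{proof}
Rescale so that $\ell=s=1$, and write $\delta=\ell'$. By a cutoff for a cube of side $r$ we mean $\chi=\chi_0^2$, where $0\leq\chi_0\leq1$ is supported in the interior, equals $1$ on the concentric cube of side $(1-L^{-3})r$, and satisfies $|\nabla^k\chi_0|\leq C_k(L^3/r)^k$.

\smallskip
\noindent\emph{Step 1: from one direction of convexity to a plane of them.}
Take normal coordinates at $x_0$ in which $\nabla\varphi(0)=e_1$ and the maximum in the margin is attained at $e_2$. Put $H=\nabla^2\varphi(0)$. Let $\theta$ be smooth and $1$-periodic, with $\theta''=1$ outside an interval of length $L^{-3}$ in each period, $|\theta|+|\theta'|\leq C$, and $|\theta''|+|\theta'''|\leq M$. With $\chi$ a cutoff for $Q$, set
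\[\varphi_1=\varphi+M^{-56}\chi\,\theta(M^{30}x_3).\]
On $Q$ we have
\[\nabla\varphi_1=e_1+O(M^{-9}),\qquad \nabla^2\varphi_1=H+M^4\chi\theta''\,dx_3^2+O(M^{-9}).\]
The second and third derivatives of $\varphi_1$ are at most $M_1:=M^{36}$. The new term in the Hessian does not involve $e_1$ or $e_2$, so \eqref{E:lip} gives $\m(\varphi_1)\geq1/(2M)$ on $Q$.

For $e=e_2\cos\alpha+e_3\sin\alpha$,
\[H(e,e)+M^4\sin^2\alpha\geq H_{22}-4M|\sin\alpha|+M^4\sin^2\alpha\geq H_{22}-4M^{-2}.\]
Therefore each point where $\chi\theta''=1$ has a $2$-plane, orthogonal to $p=\nabla\varphi_1$, \emph{all} of whose unit vectors $e$ satisfy
\begin{equation}\label{E:plane}
\nabla^2\varphi_1(e,e)+\min\{0,\nabla^2\varphi_1(\hat p,\hat p)\}\geq\frac1{2M}.
\end{equation}
These points fill all but a fraction $CL^{-3}$ of $Q$.

\smallskip
\noindent\emph{Step 2: inserting the pattern.}
Divide $Q$ into equal cubes of side $r\asymp\delta^{1/3}$, and fix $b$ so large that $r\leq M_1^{-5}$. We modify $\varphi_1$ only in those small cubes that contain a point as in \eqref{E:plane}. Fix one, and take new normal coordinates at that point. After dividing $\varphi_1$ by a constant $1+O(M^{-9})$, we may assume that $\nabla\varphi_1(0)=e_1$ and that the plane is spanned by $e_2,e_3$. Now let $H=\nabla^2\varphi_1(0)$, and define $y=(y_2,y_3)$ by
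\[y_i=x_i-\tfrac12H_{i1}x_1^2-x_1\sum_{k\geq2}H_{ik}x_k.\]
Since $\partial_1y_i=-(Hx)_i$, these functions are almost constant along gradient lines:
\[dy(\nabla\varphi_1)=O(M_1^2r^2).\]
With $\chi$ a cutoff for the small cube, set
\[\varphi'=\varphi_1+\delta\chi\,\psi(y/\delta),\qquad W=\frac{\chi h^2}{\delta}.\]
Here and below, $h$, $\psi$ and their derivatives are evaluated at $y/\delta$. The gradient $p=\nabla\varphi'$ satisfies
\begin{equation}\label{E:grad}
p=e_1+\chi\nabla\psi+O(M_1r),\qquad |dy(p)|\leq2\chi|\nabla\psi|+CM_1^2r^2.
\end{equation}
The Hessian is
\[\nabla^2\varphi'=H+\frac\chi\delta\,\nabla^2\psi(dy,dy)+\mathcal R.\]
Using $|\nabla\chi|\leq CL^3\sqrt\chi/r$, \eqref{E:psi}, and $\sqrt\chi\,|h|=\sqrt{\delta W}$, we find
\[\|\mathcal R\|\leq CM_1r^{-1}\sqrt\chi\,|h|+CM_1r\leq\tfrac1{10}\beta W+CM_1^2r.\]

At a given point, let $e^0,v$ be an orthonormal basis of the $(e_2,e_3)$-plane with $e^0\perp\nabla h$. The covectors $d\varphi'$ and $v\cdot dy$ are uniformly independent, and both are $O(M_1r)$ on $e^0$. So they have a common unit null vector $e=e^0+O(M_1r)$. Then $dy(e)\perp\nabla h$, and \eqref{E:psi} gives
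\[\nabla^2\varphi'(e,e)\geq H(e^0,e^0)+\tfrac32\beta W-CM_1^2r.\]
By \eqref{E:psi} and \eqref{E:grad}, with an absolute constant $C_0$,
\begin{align*}
\nabla^2\varphi'(\hat p,\hat p)&\geq H_{11}-CM_1\chi|h|-C_0\beta^3W-\tfrac1{10}\beta W-CM_1^4r\\
&\geq H_{11}-\tfrac12\beta W-CM_1^4r,
\end{align*}
since $\beta$ is small. Together with \eqref{E:plane}, and after undoing the normalization, this yields
\begin{equation}\label{E:margin}
\m(\varphi')\geq\frac1{4M}+\frac{\beta}{2}W.
\end{equation}

We also have $|\nabla^k\varphi'|\leq C\delta^{1-k}$ for $k=2,3$, and
\[|\nabla\varphi'|=(1+\chi^2|\nabla\psi|^2)^{1/2}+O(M^{-9}).\]
This proves (i). For (iv), let $\Theta$ be the inverse of
\[x\mapsto\delta^{-1}(x_1,y_2,y_3,x_4,\dots,x_n)-\pi k,\qquad k\in\Z^n,\]
and keep the cells lying in the concentric cube on which $\chi=1$. Then (ii) holds because the mean of $(1+|\nabla\psi|^2)^{-1/2}$ over $\K$ is less than $1$. Finally, $|h|\geq L^{-6}$ on all but a fraction $CL^{-3}$ of each cell. There $W\geq L^{-12}/\delta$, and \eqref{E:margin} gives (iii).
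\end{proof}

\subsection{Construction of the basins}
A smooth function without critical points has no basin. This is why landscapes are allowed to be maxima.

\begin{lemma}\label{L:basins}
For every $\ep>0$ there is a Lipschitz function $G$, compactly supported in the interior of $\K$, such that $P+G$ is a Euclidean landscape there, with finitely many disjoint basins covering all but a fraction $\ep$ of $\K$.
\end{lemma}

\begin{proof}
\emph{A steep valley.} Move the origin to the center of $\K$, and write $y=(x_2,x_3)$ and $z$ for the other coordinates. Then $\psi=-\beta e^{-2q}$, where $q=-\log(\cos x_2\cos x_3)=\frac12|y|^2+O(|y|^4)$ and $\nabla^2q\geq I$. For any function $F(y)$ and any unit vector $e\perp\nabla F$ in the $y$-plane,
\begin{equation}\label{E:section}
\m(x_1+F)\geq\min\{\nabla^2F(e,e),\ \Delta F\}.
\end{equation}
Indeed, the Hessian in the gradient direction is a fraction between $0$ and $1$ of $\Delta F-\nabla^2F(e,e)$.

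For small $\varrho>0$ put $v=(q+\varrho^3)^{1/4}$. Fix a disc $|y|\leq2r_0$ on which $\Delta\psi>0$ and $|\nabla q|^2\leq\frac73q$. On this disc, for unit $e\perp\nabla q$,
\[\nabla^2v(e,e)\geq\tfrac14v^{-3},\qquad \Delta v\geq\tfrac1{16}v^{-3},\qquad |\nabla^2v|\leq Cv^{-3},\qquad |\nabla v|\leq Cv^{-1}.\]
Let $\chi(y)$ be supported in the disc and equal to $1$ for $|y|\leq r_0$. Let $\theta(z)$ be supported in $|z|<1$ and equal to $1$ near $0$. Set
\[P_1=P+\eta\,\theta^2\chi v.\]
We claim that $P_1$ has positive margin for a small $\eta>0$ independent of $\varrho$. For $|y|\geq r_0$ the perturbation is $O(\eta)$ in $C^2$. For $|y|\leq r_0$, put $B=1+\eta\theta^2v^{-3}$. If $\theta$ is frozen, the Hessian is $O(B)$ and the margin is at least $cB$, by \eqref{E:section}. The derivatives of $\theta$ change the gradient by $O(\eta)$ and the Hessian by $O(\eta+\eta|\theta|v^{-1})=O(\sqrt\eta\,B)$. The claim follows from \eqref{E:lip}.

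Fix $\eta$. As $\varrho\to0$, locally uniformly in $X=(Y,Z)$,
\[\tilde P(X):=\frac{P_1(\varrho X)-P_1(0)}{\eta\sqrt\varrho}\longrightarrow2^{-1/4}|Y|^{1/2}.\]

\smallskip
\noindent\emph{A dam across the valley.} Let $\gamma(Z)$ be smooth, with $|\gamma|\leq1$, $\gamma(0)=0$, $\gamma=1$ on $|Z|=\frac12$, and $\gamma=-1$ on $|Z|=1$. Take $K>\sup\|\nabla^2\gamma\|$ and put
\[F=\sigma\big(\gamma(Z)+X_2+KX_3^2\big),\qquad\sigma>0.\]
On $Y=0$ the gradient of $F$ is nonzero, and the vector $e_3$ shows that its margin is positive. Choose $r_1$, independent of $\sigma$, so that this remains true on $\mathcal B=\{|Z|\leq1,\ |Y|\leq r_1\}$, with $|X_2+KX_3^2|\leq\frac14$ there. Take $\sigma=\sqrt{r_1}/4$.

For small $\varrho$ we have $F<\tilde P$ on $\partial\mathcal B$, so replacing $\tilde P$ by $\max\{\tilde P,F\}$ in $\mathcal B$ gives a landscape. It vanishes at $0$, and is at least $\frac34\sigma$ on the boundary of $\{|Z|<\frac12,\ |Y|<r_1\}$. Hence it has a basin. Adding a small generic constant to $F$ makes $\{F=\tilde P\}$ a null set. Undoing the rescaling, we obtain a landscape $P+G_1$ with a basin, where $G_1$ is compactly supported in the interior of $\K$ and smooth off a closed null set.

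\smallskip
\noindent\emph{Filling the volume.} Let $\varphi$ be smooth with positive margin on a bounded open set $U\subset\R^n$. Apply Lemma \ref{L:corrugation}, with $\ell$ small and then $L$ large, to grid cubes covering most of $U$. The resulting cells cover at least half of $U$. In each cell add $s\ell'\,G_1\circ\Theta^{-1}$ to $\varphi'$. By (iv), for large $L$ the result is a landscape, and each cell contains a basin that includes the image of a fixed ball. So the basins cover a fraction $c_1>0$ of $U$, with $c_1$ independent of $\varphi$ and $U$.

The level sets of a landscape are null. After removing the closures of the basins and the null set where $G_1$ is singular, we are left with a smooth function of positive margin on an open set of volume at most $(1-c_1)\vol U$. Changes compactly supported in that set do not affect the basins already made. Start with $\varphi=P$ and repeat finitely many times.
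\end{proof}

\subsection{Descent to the wavelength}
From now on $L=\log\lambda$ again.

\begin{proposition}\label{P:descent}
Let $g$ be a metric on $S^n$ and let $X\neq S^n$ be compact. Let $\Phi_0$ be a Lipschitz function on $S^n$ that is a landscape near $X$, and is smooth with positive margin on an open set $\Omega\subset X$. Fix $\ep>0$, $R_0\geq1$, and a function $G$ as in Lemma \ref{L:basins}. Then there are an envelope $\Phi$ on $X$, equal to $\Phi_0$ outside $\Omega$, and cells $\Theta(\K)\subset\Omega$ with disjoint interiors, covering $\Omega$ up to volume $\ep$, such that
\begin{equation}\label{E:cells}
\frac{\lambda^2}{R_0^2}\,\Theta^*g=dx^2+O(L^{-1}),\qquad \lambda\,\Phi\circ\Theta=c_\Theta+T_\Theta\big(P+G+O(L^{-1})\big).
\end{equation}
Here $c_\Theta$ and $T_\Theta\geq e^{\sqrt L}$ are constants. The first estimate holds in $C^2(B(0,L))$ and the second in $C^0(\K)$.
\end{proposition}

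\begin{proof}
Use a stereographic chart containing $X$. Choose a compact $Y_0\subset\Omega$ with $\vol(\Omega\setminus Y_0)<\ep/2$. Fix $\ell_0\leq1$ so that the closed $\ell_0$-neighborhood $U_0$ of $Y_0$ lies in $\Omega$. For large $L$, the function $\varphi_0=\Phi_0$ has scale $\ell_0$ on $U_0$, and every point of $Y_0$ is $\ell_0$-good. Choose a geometric progression $\ell_0,\dots,\ell_J=R_0/\lambda$ with ratio in $[L^{-2b},L^{-b}]$. Thus $J\asymp L/\log L$.

Given $\varphi_{k-1}$ and $Y_{k-1}$, let $U_k$ be the union of the grid cubes of side $M^{-10}\ell_{k-1}$ that meet $Y_{k-1}$. Apply Lemma \ref{L:corrugation} in each of them, with $\ell'=\ell_k$. Call the new function $\varphi_k$, and let $Y_k$ be the union of the sets in (iii). Then $\varphi_k$ has scale $\ell_k$ on $U_0$, and
\begin{equation}\label{E:nested}
\vol Y_k\geq(1-L^{-2})\vol Y_{k-1},\qquad \mathrm{dist}(U_{k+1},S^n\setminus U_k)\geq\ell_k/2.
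\end{equation}
By (i), $c\leq|\nabla\varphi_k|\leq C2^J=\lambda^{o(1)}$ on $U_0$. By (ii), $\int_{U_k}|\nabla\varphi_k|^{-1}\leq C(1-c)^k$.

We intervene once, at the step $k_0=\lfloor J/2\rfloor$, and delete from $Y_{k_0}$ the points where $|\nabla\varphi_{k_0}|<e^{3\sqrt L}$. By Markov's inequality their volume is $o(1)$. On the cubes used at all later steps, the gradients are then at least $e^{2\sqrt L}$. For $k\leq k_0$ we have $\lambda\ell_k\geq\lambda^{1/3}$. In both cases,
\begin{equation}\label{E:large}
\lambda\ell_k|\nabla\varphi_k|\geq e^{2\sqrt L}\qquad\text{on }U_k.
\end{equation}

The cells of the last step cover $\Omega$ up to volume $\ep/2+o(1)$. Define $\Phi$ by adding $s\ell_J\,G\circ\Theta^{-1}$ to $\varphi_J$ in each of them. Then $\Phi$ is $\lambda$-Lipschitz, and \eqref{E:cells} holds with $T_\Theta=R_0s$.

It remains to check Definition \ref{D:envelope}. Consider first $\varphi_J$, with the conventions $U_{J+1}=\emptyset$, $\varphi_{J+1}=\varphi_J$ and $\ell_{J+1}=\ell_J$. Let $x\in U_k\setminus U_{k+1}$ with $k\geq1$. By \eqref{E:nested}, $\varphi_J=\varphi_{k+1}$ on $B(x,\ell_{k+1}/2)$, while $\varphi_{k+1}=\varphi_k$ near $x$. Put $s=|\nabla\varphi_k(x)|$. The margin $\mu$ at $x$ is at least $L^{-C}s/\ell_k$. Within distance $L^{-C}\ell_k$ of $x$, the second and third derivatives are at most $L^Cs/\ell_k$ and $L^Cs/\ell_k^2$. Taylor's formula gives the required lower bound, with
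\[p=\nabla\varphi_k(x),\qquad H=\nabla^2\varphi_k(x)-\tfrac\mu4I,\qquad \ell=L^{-C'}\ell_k.\]
Here $\m(p,H)\geq\mu/2$, and \eqref{E:large} gives $\lambda s\ell\geq e^{\sqrt L}$. For $x\in X\setminus U_1$, apply the same argument to $\varphi_1-\Phi_0$ plus a smooth branch of $\Phi_0$ that is active at $x$.

This settles all points outside the images $\Theta(\K')$, where $\K'$ is a fixed compact neighborhood of $\mathrm{supp}\,G$ in the interior of $\K$. By compactness, at each point of $\K'$ the landscape $P+G$ is touched from below, on a ball of fixed radius, by a smooth function with bounded $C^3$ norm whose gradient and margin are bounded below. The resulting quadratic lower bounds survive the $O(L^{-1})$ errors in Lemma \ref{L:corrugation}(iv). So Definition \ref{D:envelope} also holds on $\Theta(\K')$, with $\ell\asymp\ell_J$.
\end{proof}

\section{Tiling by a monochromatic wave}\label{S:tiling}

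\subsection{The initial landscape}
View $S^n$ in $\R^{n+1}$ and write $x_1+ix_2=e^{i\vartheta}\cos\tau$. Thus $\tau\in[0,\frac\pi2]$ is the round distance to a great circle $\Gamma$. For a small fixed $\sigma>0$ put
\[d=\tfrac\pi2-\tau,\qquad d'=\sigma(1+x_1+x_2^2),\qquad \Psi=\max\{d,d'\}.\]
Then $\Psi=d'$ where $d\leq\sigma/2$, and $\Psi=d$ where $d\geq3\sigma$. The set $\{d=d'\}$ is null, since the two gradients differ on it.

Let $\mathcal G$ be the set of smooth metrics that are round near $\Gamma$, and for which $d$ has positive margin on $\{\sigma/2\leq d<\pi/2\}$ and $d'$ has positive margin on $\{d\leq3\sigma\}$. For such metrics $\Psi$ is a landscape on $S^n\setminus\Gamma$.

The round metric belongs to $\mathcal G$. Indeed, $\nabla^2d$ vanishes in the gradient direction and equals $\cot d$ in the $\vartheta$ direction. On $\{d=0\}$ we have $\nabla d'=\sigma e_1$ and $\nabla^2d'=2\sigma\,dx_2^2$, which suffices when $\sigma$ is small. Membership in $\mathcal G$ is preserved by $C^1$-small perturbations supported in a fixed compact subset of $S^n\setminus\Gamma$.

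\begin{proposition}\label{P:step}
Let $g\in\mathcal G$, $f\in E_1(\R^n)$ and $R,\ep>0$. Every $C^\infty$ neighborhood of $g$ contains a metric in $\mathcal G$ with a simple eigenvalue, as large as we wish, that has an eigenfunction $\ep$-tiled by $f|_{Q_R}$.
\end{proposition}

The proof takes up the next two subsections. It is enough to obtain $C\ep$ in place of $\ep$.

\subsection{Building the approximate eigenfunction}
Choose $\tau_0$ so that the tube $\{\tau\leq8\tau_0\}$ has volume less than $\ep$ and $g$ is round on it. Let $\lambda^2=m(m+n-1)$ with $m$ a large integer. In the tube,
\[v_0=\re(x_1+ix_2)^m\]
solves $(\Delta_g+\lambda^2)v_0=0$. Put $E_0=\cos^m\tau$, and let $\chi_0$ be a cutoff equal to $1$ for $\tau\leq6\tau_0$ and to $0$ for $\tau\geq7\tau_0$. Set
\[\Phi_0=\log\cos5\tau_0+\ep_0\Psi,\qquad X=\{\tau\geq3\tau_0\},\qquad \Omega=\{\tau>8\tau_0,\ d\neq d'\}.\]
For a small fixed $\ep_0>0$, the ratio $E_0/e^{\lambda\Phi_0}$ is exponentially large for $\tau\leq4\tau_0$ and exponentially small for $\tau\geq6\tau_0$.

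Take $G$ from Lemma \ref{L:basins}, with basins $D_i$ at levels $b_i$. Choose $\eta>0$ so that the sets
\[D_i'=D_i\cap\{P+G<b_i-3\eta\}\]
cover all but a fraction $2\ep$ of $\K$. Choose $R_0$ so large that $\bigcup R_0D_i'$ contains disjoint translates $z+Q_R$ covering all but a fraction $3\ep$ of $R_0\K$. By the Lax--Malgrange Theorem there is $W\in E_1(\R^n)$ with
\[\|W(z+\cdot)-f\|_{C^1(Q_R)}<\ep\qquad\text{for all these }z.\]
By Sard's theorem, after adding a small generic combination of $\cos x_1$ and $\sin x_1$, we may assume that $0$ is a regular value of $W$.

Now apply Proposition \ref{P:descent} and put $E=e^{\lambda\Phi}$. Fix an open ball containing $R_0\K$ for which $1$ is not a Dirichlet eigenvalue. For each cell, solve the Dirichlet problem on this ball, with the boundary values of $W$, for the rescaled metric in \eqref{E:cells}. This gives an exact solution $v_\Theta$ of $(\Delta_g+\lambda^2)v_\Theta=0$ near the cell, with
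\[v_\Theta(\Theta(x/R_0))=W(x)+o(1)\qquad\text{in }C^1(R_0\K).\]
Fix cutoffs $\chi_i'\in C_c^\infty(D_i)$ equal to $1$ on $D_i\cap\{P+G\leq b_i-\eta\}$. For each pair $\alpha=(\Theta,i)$ set
\[E_\alpha=\exp\big(c_\Theta+T_\Theta(b_i-2\eta)\big),\qquad v_\alpha=E_\alpha v_\Theta,\qquad \chi_\alpha=\chi_i'\circ\Theta^{-1}.\]
We let $\alpha$ take the value $0$ as well. The supports of the $\chi_\alpha$ are disjoint, and on each of them
\[|\nabla^kv_\alpha|\leq C_k\lambda^kE_\alpha,\qquad |\nabla^k\chi_\alpha|\leq C_k\lambda^k,\qquad |v_\alpha|+|\nabla v_\alpha|\geq cE_\alpha.\]
Since $T_\Theta\geq e^{\sqrt L}$, we obtain from \eqref{E:cells}
\begin{equation}\label{E:dominance}
E_\alpha\leq e^{-L^2}E\ \text{ on }\mathrm{supp}\,\chi_\alpha\cap\mathrm{supp}(1-\chi_\alpha),\qquad E\leq e^{-L^2}E_{(\Theta,i)}\ \text{ on }\Theta(D_i').
\end{equation}
Put $E_*=E+\sum\chi_\alpha E_\alpha$. Then $\log E_*$ is $C\lambda^2$-Lipschitz.

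Fix a large $N$. Let $\{w_\iota\}$ consist of the packets of Proposition \ref{P:packets} at the points of a $\lambda^{-10}$-net in $X$; there are $O(\lambda^{10n})$ of them. With $\xi_\iota$ independent and uniform in $[-1,1]$, define
\[u=\sum_\alpha\chi_\alpha v_\alpha+\sum_\iota\xi_\iota w_\iota,\qquad r=(\Delta_g+\lambda^2)u.\]
By the first inequality in \eqref{E:dominance}, for $k\leq N$,
\begin{equation}\label{E:upper}
|\nabla^ku|\leq\lambda^{10n+3k+1}E_*,\qquad |\nabla^kr|\leq\lambda^{10n+1-N}E_*.
\end{equation}
We claim that for some choice of the $\xi_\iota$, and with $K$ depending only on $n$,
\begin{equation}\label{E:lower}
|u|+|\nabla u|\geq\lambda^{-K}E_*\qquad\text{on }S^n.
\end{equation}
Outside $X'=\{E_*\leq\lambda^{10n+5}E\}$, a single $v_\alpha$ dominates and $\chi_\alpha=1$ nearby, so \eqref{E:lower} holds for all coefficients.

Now let $x\in X'$, and note that $X'\subset X$. The $1$-jets at $x$ of the $n+1$ packets of a nearest net point have least singular value at least $c\lambda^{-3}E(x)$. Conditioning on the other coefficients, we get
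\[\mathbb P\big(|u(x)|+|\nabla u(x)|\leq2\lambda^{-K}E_*(x)\big)\leq\lambda^{(C_n-K)(n+1)}.\]
By \eqref{E:upper}, it is enough to avoid this event on a $\lambda^{-K-C_n}$-net in $X'$. Such a net has $O(\lambda^{(K+C_n)n})$ points. For large $K$ the union bound proves \eqref{E:lower}.

By the second inequality in \eqref{E:dominance}, on each $\Theta(D_i')$ the packets are negligible. Hence $u$ satisfies the inequalities defining a $C\ep$-tiling, with the maps $x\mapsto\Theta((z+x)/R_0)$ and the constants $E_{(\Theta,i)}^{-1}$. Also, $u=v_0$ for $\tau\leq2\tau_0$.

\subsection{Building the perturbation}
Call a function \emph{negligible} if, for any given $k$, it is $O(\lambda^{-k})$ in $C^k$ once $N$ is chosen large enough. We multiply $u$ by $1$ plus a negligible function and change $g$ negligibly. This preserves the tiling.

\smallskip
\noindent{\bf The error as a potential.}
Put $a=-r/(|\nabla u|^2+\lambda^2u^2)$ and $u_1=u(1+\frac12au)$. A direct computation gives
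\[(\Delta_g+\lambda^2)u_1=u\big(a\Delta_gu+2\nabla a\cdot\nabla u+\tfrac12u\Delta_ga-\tfrac12\lambda^2au\big).\]
By \eqref{E:upper} and \eqref{E:lower}, both $au$ and the expression in parentheses are negligible, because the powers of $E_*$ cancel. Thus $(\Delta_g+\lambda^2+V)u_1=0$ with $V$ smooth and negligible.

\smallskip
\noindent{\bf The potential as a conformal factor.}
Let $p=\frac{n+2}{n-2}$. The equation
\[\big(-\Delta_g+(p-1)\lambda^2\big)\omega=V(1+\omega)-\lambda^2\big((1+\omega)^p-1-p\omega\big)\]
has a smooth negligible solution. This follows by contraction in the Sobolev algebra $H^k$, with $k$ large, since the operator on the left has an inverse of norm $O(\lambda^{-2})$. For $\phi=1+\omega$ it reads $\Delta_g\phi=\lambda^2(\phi^p-\phi)-V\phi$. Therefore
\[\dv\big(\phi^2\nabla(u_1/\phi)\big)=\phi\Delta_gu_1-u_1\Delta_g\phi=-\lambda^2\phi^{p+1}(u_1/\phi).\]
This says that $u_1/\phi$ is an eigenfunction of the metric $\phi^{4/(n-2)}g$ with eigenvalue $\lambda^2$.

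\smallskip
\noindent{\bf Keeping the metric round near $\Gamma$.}
Replace $\phi$ by $\phi_1=1+\chi\omega$, where $\chi=0$ for $\tau\leq\tau_0$ and $\chi=1$ for $\tau\geq2\tau_0$. Put $g_1=\phi_1^{4/(n-2)}g$ and $u_2=u_1/\phi_1$. The error $r_2=(\Delta_{g_1}+\lambda^2)u_2$ is supported in $\tau_0\leq\tau\leq2\tau_0$, and $r_2/E_0$ is negligible. In this region $|\nabla v_0|\geq mE_0\tan\tau$, so $|\nabla u_2|\geq c\lambda E_0$. Computing in the metric $g_1$, set
\[a_2=-\frac{r_2}{|\nabla u_2|^2},\qquad A=1+a_2u_2,\qquad B=1-\lambda^{-2}\dv(a_2\nabla u_2).\]
Then $A-1$ and $B-1$ are negligible, and $\dv(A\nabla u_2)+\lambda^2Bu_2=0$.

Define $g_2$ by multiplying $g_1$ by $B/A$ along $\nabla u_2$, and by $(AB)^{1/(n-1)}$ on its orthogonal complement. This multiplies the volume form by $B$ and the gradient of $u_2$ by $A/B$. Hence
\[\Delta_{g_2}u_2+\lambda^2u_2=0.\]
For $\tau\leq\tau_0$, the metric $g_2$ is round and $u_2=v_0$.

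\smallskip
\noindent{\bf Making the eigenvalue simple.}
Suppose that $v$ is an eigenfunction with the same eigenvalue, not proportional to $u_2$. Since $|\nabla v_0|^2=m^2(\cos^{2m-2}\tau-v_0^2)$, there is a small ball in $\{\tau_0/2<\tau<\tau_0\}$ on which $u_2$ and $|\nabla u_2|^2$ have independent differentials.

If $\nabla v$ were parallel to $\nabla u_2$ on this ball, then locally $v=F(u_2)$ with
\[F''(u_2)|\nabla u_2|^2=\lambda^2\big(u_2F'(u_2)-F(u_2)\big).\]
Both sides would vanish, so $v$ would be a multiple of $u_2$ on an open set. This contradicts unique continuation. Since $n-1\geq2$, there is therefore a trace-free symmetric endomorphism $S$, supported in the ball, with $S\nabla u_2=0$ and $\int\langle S\nabla v,\nabla v\rangle\neq0$.

The metrics $g_2(e^{tS}\cdot,\cdot)$ have the same volume form and give $u_2$ the same gradient. So $u_2$ remains an eigenfunction with eigenvalue $\lambda^2$. The first variation of the Dirichlet form does not vanish on the eigenspace, so the multiplicity drops for small $t\neq0$. Repeating this in disjoint balls makes $\lambda^2$ simple. Taking $N$ and then $m$ large proves Proposition \ref{P:step}.\qed

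\subsection{Proof of Theorem \ref{T:tiling}}
It suffices to treat rational $R$ and $\ep$, and $f$ in a countable set dense in $E_1(\R^n)$ for local $C^1$ convergence. List these triples $(f_k,R_k,\ep_k)$ so that each occurs infinitely often. Let $\mathcal O_k$ be the set of metrics with a simple eigenvalue greater than $k$ that has an eigenfunction $\ep_k$-tiled by $f_k|_{Q_{R_k}}$. It is open, because a simple eigenvalue and its eigenfunction, in the $C^1$ norm, depend continuously on the metric.

Start with a small closed ball about the round metric in the Fr\'echet space of smooth symmetric tensors. By Proposition \ref{P:step}, we can choose nested closed balls, with centers in $\mathcal G$ and radii tending to zero, the $k$-th of which lies in $\mathcal O_k$. Their common point is $g_*$.\qed

\section{Number of nodal domains}\label{S:count}

In this section we prove Theorem \ref{T:pleijel}. We write $\lambda_1(U)$ for the first Dirichlet eigenvalue of $U$. By Weyl's law, the index of the eigenvalue $\lambda^2$ is asymptotic to $(2\pi)^{-n}\omega_n\lambda^n\vol\mathcal M$. So (i) is a statement about the ratio $\mathcal N(u)/(\lambda^n\vol\mathcal M)$.

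\smallskip
\noindent{\bf The upper bound in (i).}
Cover $\mathcal M$ by finitely many open sets $O_a$, each $(1+\ep)$-bi-Lipschitz to a cube of side $R_a$, with $\sum R_a^n\leq(1+C\ep)\vol\mathcal M$. Take smooth $\chi_a$ supported in $O_a$ with $\sum\chi_a^2=1$. For each nodal domain $D$,
\[\sum_a\int_D|\nabla(\chi_au)|^2\leq(\lambda^2+C_\ep)\sum_a\int_D(\chi_au)^2.\]
Thus $\lambda_1(D\cap O_a)\leq\lambda^2+C_\ep$ for some $a$. For large $\lambda$ it follows that
\[\mathcal N(u)\leq\sum_aN\big((1+C\ep)\lambda R_a\big)\leq(1+C\ep)\,\delta_n\lambda^n\vol\mathcal M.\]

\smallskip
\noindent{\bf The lower bound in (i).}
Fix $R'>R$. Dilating and then shrinking an optimal family for $Q_R$, we find $N(R)$ smoothly bounded open sets $U_i$, with disjoint closures in the interior of $Q_{R'}$ and with $\lambda_1(U_i)<1$.

The complement of their union has finitely many components. Draw a line through each component, and delete thin closed tubes around these lines from the $U_i$. Lines have capacity zero when $n\geq3$, so we can keep $\lambda_1(U_i)<1$. The complement now has no compact component. After a slight dilation, $1$ is not a Dirichlet eigenvalue of any $U_i$.

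Let $f_i$ solve $\Delta f_i+f_i=0$ in $U_i$, with boundary value $-1$. It is continuous up to the boundary, by the exterior cone condition. If $\phi_i\geq0$ is a ground state of $U_i$, then
\[\int f_i\phi_i=\frac{\lambda_1(U_i)}{1-\lambda_1(U_i)}\int\phi_i>0.\]
So $f_i$ is positive somewhere. Every function uniformly close to $f_i$ on the compact set $\{f_i\geq-\frac12\}$ therefore has a nodal domain inside that set. The Lax--Malgrange Theorem gives one $f\in E_1(\R^n)$ close to all the $f_i$ on these sets.

For small $\ep$, an eigenfunction $\ep$-tiled by $f|_{Q_{R'}}$ has at least $N(R)$ nodal domains in each tile, and at least $(1-C\ep)(\lambda/R')^n\vol S^n$ tiles. Apply Theorem \ref{T:tiling}, let $\ep\to0$ and $R'\to R$, and take the supremum over $R$. This gives $\Pl(S^n,g_*)\geq\mathfrak P_n$. The eigenvalues used are simple, so the choice of basis does not matter.

\smallskip
\noindent{\bf Comparison with boxes.}
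Let $k_1,k_2,k_3$ be unit vectors in $\R^2$ with sum zero. The hexagon $\{|k_i\cdot x|<\pi\text{ for all }i\}$ has area $2\sqrt3\,\pi^2$. The function
\[v=1+\sum_i\cos(k_i\cdot x)=4\prod_i\cos\frac{k_i\cdot x}2\]
vanishes on its boundary and satisfies $-\Delta v=v-1$. The means of $v$ and $v^2$ over the hexagon are $1+4/\pi^2$ and $\frac52+8/\pi^2$. So the Rayleigh quotient of $v$ is
\[\frac{3\pi^2+8}{5\pi^2+16}=0.5755\ldots<\frac1{\sqrt3}.\]
Hence the regular hexagon with $\lambda_1=2/n$ has area less than $n\pi^2$. Its product with $(0,\pi\sqrt n)^{n-2}$ has $\lambda_1=1$ and tiles $\R^n$. Therefore $\delta_n>(\pi\sqrt n)^{-n}$, which is $\mathfrak P_n>\rho_n$.

\smallskip
\noindent{\bf Comparison with Pleijel's bound.}
Let $B$ be the ball of radius $j$, so that $\lambda_1(B)=1$. The Faber--Krahn inequality gives $\delta_n\leq1/\vol B$, which is $\mathfrak P_n\leq\gamma_n$.

For the other direction, let $\phi\geq0$ be the $L^2$-normalized ground state of $B$, extended by zero. Take a Poisson process of intensity $\eta/\vol B$, with $\eta=1/(8n)$. For each of its points $z$ put
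\[\phi_z=\phi(\cdot-z),\qquad v_z=\Big(\phi_z-\max_{z'\neq z}\phi_{z'}\Big)_+.\]
The open sets $\{v_z>0\}$ are disjoint. Let $O_z$ be the part of $z+B$ covered by the other balls; off $O_z$ we have $v_z=\phi_z$. Conditionally on $z$ being a point of the process,
\[\mathbb E\int_{O_z}\phi_z^2\leq\eta,\qquad \mathbb E\int_{O_z}|\nabla v_z|^2\leq2\,\mathbb E\int_{O_z}\Big(|\nabla\phi_z|^2+\sum_{z'\neq z}|\nabla\phi_{z'}|^2\Big)\leq4\eta.\]
By Markov's inequality, with probability at least $\frac12$ the Rayleigh quotient of $v_z$ is at most $\Lambda=(1+16\eta)/(1-4\eta)$. Counting such $z$ in a large cube and dilating by $\sqrt\Lambda$, we get
\[\delta_n\geq\frac{\eta}{2\Lambda^{n/2}\vol B}\geq\frac c{n\vol B}.\]
This completes the proof of Theorem \ref{T:pleijel}.\qed

\section{Topology of the zero set components}\label{S:topology}

We now prove Theorem \ref{T:topology}. Fix a small $\ep>0$ and put $a=\pi\sqrt n/(1-2\ep)$. Constants in this section do not depend on $\ep$ or $\mu$.

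Given $t\in H(n-1)$, choose a hypersurface of type $t$ with bounded side $A$. After applying a diffeomorphism of $\R^n$, we may assume that
\[[\ep,1-\ep]^n\subset A\subset\overline A\subset(0,1)^n.\]
We then follow \cite[Section 3]{CS}. A small isotopy makes $\partial A$ real analytic. Let $A_t$ be the dilate of $A$ with $\lambda_1(A_t)=1$. Its positive ground state extends across $\partial A_t$ as a solution of $\Delta f+f=0$, with nonzero gradient on $\partial A_t$. By monotonicity of $\lambda_1$, the dilation factor lies in $[\pi\sqrt n,a]$. So $\overline{A_t}$ lies in the interior of $Q_a$, and $A_t$ contains a closed cube of side $(1-2\ep)^2a$.

Divide a large cube $Q_{ka}$ into $k^n$ cubes of side $a$. Place a translate of some $A_t$ in each, so that the distribution of the types is within $\ep$ of $\mu$ in total variation. Thicken these domains by thin collars. The complement of their union is connected, since each has a connected boundary. The Lax--Malgrange Theorem gives $f\in E_1(\R^n)$ that is $C^1$-close to all the extended ground states near the closures of the domains.

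Let $u$ be an eigenfunction of $g_*$ that is $\ep'$-tiled by $f|_{Q_{ka}}$, with $\ep'<\ep$ sufficiently small. By the implicit function theorem, each small cube of each tile contains a positive nodal domain of $u$, bounded by a single component of the prescribed type. These domains cover all but $C\ep$ of the volume, and there are $(1+O(\ep))(\lambda/a)^n\vol S^n$ of them.

By the Faber--Krahn inequality, every nodal domain has volume at least $c\lambda^{-n}$. So there are at most $C\ep\lambda^n$ other nodal domains. Since $0$ is a regular value and each component separates $S^n$, we have $|\mathcal C(u)|=\mathcal N(u)-1$. Therefore
\[|\mathcal C(u)|\asymp\lambda^n,\qquad \|\mu_{\mathcal C(u)}-\mu\|_{TV}\leq C\ep,\qquad \vol\{u<0\}\leq C\ep.\]
Theorem \ref{T:tiling} supplies such $u$ with arbitrarily large simple eigenvalues. Letting $\ep\to0$ finishes the proof.\qed

\end{document}
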